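\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[in]{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\mathop{\mathrm{Im}}\nolimits}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{constr}[theorem]{Construction}
\newtheorem{defin}[theorem]{Definition}

\title{A converse to the Bellows Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth isotopy of a closed connected surface in~$\E^3$ can be uniformly approximated by flexes of embedded polyhedra if and only if the enclosed volume is constant. Thus, up to an arbitrarily small error, Sabitov's theorem is the only restriction on the motion of an embedded flexible polyhedron. For instance, such a polyhedron can pass from almost a round ball to almost any other smooth ball of the same volume. The approximating polyhedra have large genus.
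\end{abstract}

\maketitle

\section{Introduction}

A closed polyhedral surface is called \textit{flexible} if it can change its shape while each face moves as a rigid plate. Flexibility is exceptional. Convex polyhedra are rigid by Cauchy's theorem~\cite{Cau13}, and generic ones are rigid by the theorems of Gluck~\cite{Glu75} and Fogelsanger~\cite{Fog88}. The first examples were the self-intersecting octahedra of Bricard~\cite{Bri97}. Eighty years later Connelly~\cite{Con77} managed to remove the self-intersections, and obtained an embedded flexible polyhedron. Further embedded examples are due to Steffen, Shtogrin~\cite{Sht13} and others, see the survey~\cite{Gai16}. Gaifullin~\cite{Gai13} showed that flexible polyhedra exist in all dimensions by classifying the flexible cross-polytopes.

The best known results of the theory say what a flexible polyhedron cannot do. Sabitov~\cite{Sab98} proved the \textit{Bellows Conjecture}~\cite{Con78}: the enclosed volume does not change during a flex. Another proof is given in~\cite{CSW97}, and the theorem is extended to all dimensions in~\cite{Gai14}. The total mean curvature is constant by a theorem of Alexander~\cite{Ale85}, and the Dehn invariant is constant by a theorem of Gaifullin and Ignashchenko~\cite{GaIg18}. On the other hand, Alexandrov~\cite{Ale20} showed that the eigenvalues of the Laplacian in the enclosed domain may vary. The known examples do not indicate how long the list of invariants should be, or whether a flexible polyhedron can change its shape in any substantial way.

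Here we determine what an embedded flexible polyhedron can do. Let a smooth closed connected surface move in~$\E^3$ without self-intersections. It may stretch and bend arbitrarily, provided that the enclosed volume stays constant. We show that some embedded flexible polyhedron repeats this motion with any prescribed accuracy (Theorem~\ref{theorem_main}). By Sabitov's theorem the condition on the volume is necessary. Hence the volume is the only invariant of flexes that depends continuously on the shape of a body (Corollary~\ref{cor_invariants}). The price is that the polyhedron has many small handles.

The theorem is an analogue, for motions, of the approximation theorems of Nash~\cite{Nas54}, Kuiper~\cite{Kui55}, and Burago and Zalgaller~\cite{BuZa95} for isometric embeddings. It differs in nature from the universality theorems for linkages, see~\cite{KaMi02}. A linkage, or a swarm of rigid blocks connected by joints, has gaps and obeys no law of conservation of volume. Our polyhedron has to stay close to the moving surface and has to separate the inside from the outside at all times.

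The method is as follows. We replace the surface by a thin laminate of alternating layers of solid and of air. Two kinds of stages alternate. In one kind, the solid layers move as collections of rigid tiles, and the air layers change their thickness. In the other kind, the air layers move as rigid tiles, and the solid layers change their thickness. Convex integration~\cite{Gro86} gives a motion of the laminate in which the layers are hardly stretched, and the constancy of the volume is what keeps all thicknesses positive. The tiles are then connected by joints made of Bricard's octahedra. For this we develop the device by which Connelly removed intersections of edges in~\cite{Con77}.

Section~\ref{section_main} contains the definitions and the statements. In Section~\ref{section_truss} we show that a hinge can be replaced by a system of hinges running along any given arc. In Section~\ref{section_seams} this is used to turn piecewise rigid motions with small jumps into flexes. Section~\ref{section_collar} deals with convex integration. The polyhedron is built in Section~\ref{section_constr}, and Section~\ref{section_concl} lists some questions that we leave open.

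\section{Flexes and isotopies}\label{section_main}

Let $K$ be a triangulated closed connected oriented surface. A \textit{polyhedron} is a map $P\colon K\to\E^3$ that is linear on every triangle. A \textit{flex} is a continuous family of polyhedra~$P_t$ with constant edge lengths. It is \textit{embedded} if every~$P_t$ is injective. Note that a polyhedron is injective if and only if disjoint simplices have disjoint images.

Let $\Sigma$ be a smooth closed connected oriented surface, and let $f_t\colon\Sigma\to\E^3$, $t\in[0,1]$, be a smooth isotopy. We denote by~$\Omega_t$ the body bounded by~$f_t(\Sigma)$.

\begin{defin}
A flex $P_t\colon K\to\E^3$, $t\in[0,1]$, is \textit{$\eps$-close} to~$f_t$ if there is a continuous map $\pi\colon K\to\Sigma$ of degree one such that $|P_t(y)-f_t(\pi(y))|<\eps$ for all $y\in K$ and all~$t$.
\end{defin}

In this case the Hausdorff distance between $P_t(K)$ and~$f_t(\Sigma)$ is at most~$\eps$. Moreover, $P_t$ and~$f_t$ have the same winding number about any point at distance at least~$\eps$ from~$f_t(\Sigma)$. So, if $P_t$ is embedded, the body that it bounds coincides with~$\Omega_t$ outside the $\eps$-neighbourhood of~$f_t(\Sigma)$.

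\begin{theorem}\label{theorem_main}
The following conditions are equivalent:
\begin{enumerate}
\item The volume of\/~$\Omega_t$ does not depend on~$t$.
\item For every $\eps>0$ there is an embedded flex that is $\eps$-close to~$f_t$.
\end{enumerate}
\end{theorem}

The volume of the $\eps$-neighbourhood of~$f_t(\Sigma)$ tends to zero with~$\eps$, so (2) implies~(1) by Sabitov's theorem. The converse is proved in Sections~\ref{section_truss}--\ref{section_constr}.

By a \textit{body} we mean a compact domain with connected smooth or polyhedral boundary. As the distance between two bodies we take the sum of the Hausdorff distances between the bodies and between their boundaries. An isotopy between two bodies of equal volume can be made to preserve the volume by a time-dependent homothety. This gives two corollaries.

\begin{cor}
Let $\Omega_0$ and~$\Omega_1$ be smooth isotopic bodies of equal volume. Then some embedded flex starts arbitrarily close to~$\Omega_0$ and ends arbitrarily close to~$\Omega_1$.
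\end{cor}

\begin{cor}\label{cor_invariants}
Suppose that a continuous function on the space of bodies is constant along all embedded flexes. Then its restriction to each isotopy class of smooth bodies is a function of the volume.
\end{cor}

\section{Bricard graphs and trusses}\label{section_truss}

Let $A,B,C$ be points, and let $A',B',C'$ be their images under a half-turn about a line. Consider the octahedron with the diagonals $AA'$, $BB'$, $CC'$, and assume that its vertices are distinct and its faces are non-degenerate. Its eleven edges other than~$AC$ form a \textit{Bricard graph} with \textit{ends} $A$ and~$C$. The \textit{standard drawing} of this graph in a strip consists of the path $AC'A'C$ along the middle of the strip, the vertex~$B$ on the left, and the vertex~$B'$ on the right, each joined to the four vertices of the path. The inner regions of the drawing correspond to six faces of the octahedron. The left and the right regions correspond to the faces $ABC$ and~$AB'C$.

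The next lemma is a form of the classical count of parameters for Bricard's line-symmetric octahedra, cf.~\cite{Gai16}.

\begin{lem}\label{lem_Bricard}
Let $X$ be $C$ or~$C'$. Suppose that the three edges of the octahedron at~$A$ other than~$AX$ are linearly independent. Then the octahedron has a flex in which the dihedral angle at~$AX$ is a parameter. This flex depends smoothly on the symmetric octahedron.
\end{lem}

\begin{proof}
Fix the axis of symmetry. Up to the isometries preserving it, symmetric octahedra depend on $9-2=7$ parameters. They have six independent edge lengths. We check that these lengths and the angle at~$AX$ are local coordinates. Consider an infinitesimal symmetric deformation that preserves all seven quantities. The sum of the unit vectors along the four edges at~$A$, multiplied by the rates of change of the dihedral angles, is zero. Hence all four rates vanish, and $A,B,B',C,C'$ move by a single Killing field. This field agrees with its image under the half-turn at the points $B,B',C,C'$, which are not collinear. So the field is symmetric, and the deformation is trivial.
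\end{proof}

We call a Bricard graph \textit{regular} if the edges $AB$, $AB'$, $AC'$ are linearly independent.

\begin{defin}
A \textit{truss} with ends $p$ and~$q$ is a graph obtained from the segment~$pq$ by repeating finitely many times the following operation: replace a subsegment~$AC$ of an edge by a regular Bricard graph with ends $A$ and~$C$.
\end{defin}

A truss also has a standard drawing in a strip. By Lemma~\ref{lem_Bricard} and induction, a truss works as a hinge in the following sense.

\smallskip
(H) \textit{Let the left and the right regions of the drawing be assigned rigid motions that differ by a small rotation about the line~$pq$. Then the inner regions can be assigned rigid motions, continuous in the angle and trivial relative to the left region for the zero angle, so that any two adjacent regions differ by a rotation about their common edge.}
\smallskip

The following non-regular Bricard graph will allow two hinges to cross.

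\begin{lem}\label{lem_crossing}
Let $\ell$ and~$\ell'$ be skew lines, let $A\ne C$ be points of~$\ell$, and choose a direction of rotation about~$\ell$. There is a Bricard graph with ends $A$ and~$C$ with the following properties. The lines $AB$, $AC'$, $AB'$ meet~$\ell'$ at three distinct points. The octahedron has a flex in which $ABC$ is fixed and $AB'C$ turns in the chosen direction through any sufficiently small angle. The graph and the flex can be chosen to vary continuously under small changes of $A$, $C$ and~$\ell'$.
\end{lem}

\begin{proof}
Let $\Pi$ be the plane through $A$ and~$\ell'$; then $C\notin\Pi$. Take $C'\in\Pi$ so that $|AC'|>|AC|$ and the line~$AC'$ meets~$\ell'$. Let $U$ be the point of the segment~$AC'$ equidistant from $C$ and~$C'$, and let $V$ be the midpoint of~$CC'$. Take a short vector $u\ne0$ parallel to~$\Pi$ and orthogonal to~$UV$, and put $B=U+u$, $B'=U-u$. The half-turn about~$UV$ interchanges $B$ with~$B'$ and $C$ with~$C'$, and it defines~$A'$. The vector~$u$ is not parallel to~$AC'$, since otherwise $UV$ would be orthogonal to two sides of the triangle~$ACC'$ in whose plane it lies. So the ray~$AC'$ passes strictly between the rays $AB$ and~$AB'$, and all three lines meet~$\ell'$.

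The edges $AB$, $AB'$, $AC$ are independent. By Lemma~\ref{lem_Bricard}, there is a flex parametrized by the deviation~$\psi$ of the dihedral angle at~$AC'$ from the straight angle. In this flex $\cos\angle BAB'$ increases by $k(1-\cos\psi)$, where $k=\sin\angle BAC'\,\sin\angle C'AB'>0$. On the other hand, $\cos\angle BAB'$ is a function of the dihedral angle at~$AC$ with non-zero derivative. Hence, for $\psi\ge0$, the face $AB'C$ turns towards~$ABC$, and $\psi$ is a continuous function of the angle of this turn. Interchanging the names of $B$ and~$B'$ reverses the direction.
\end{proof}

Now we show that a truss can be laid along any arc.

\begin{propos}\label{propos_truss}
There is a constant~$C_0$ with the following property. Let $S$ be an embedded polyhedral surface, and let $\CO$ be a finite polygonal graph. Let $\kappa\subset S$ be a polygonal arc with ends $p\ne q$ that meets~$\CO$ at most in its ends and lies in a ball of radius~$r$. Then there are a truss~$T$ with ends $p$ and~$q$, and a piecewise linear homeomorphism of\/~$\E^3$ that takes the standard drawing of~$T$ in a narrow strip of~$S$ along~$\kappa$ onto~$T$. The homeomorphism is the identity on~$\CO$ and outside the concentric ball of radius~$C_0r$.
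\end{propos}

\begin{proof}
Say that an embedding of the graph of a truss \textit{follows} an arc if an ambient isotopy fixed on the obstacle takes it to the standard drawing in a ribbon along this arc. In Steps 1--3 every truss begins and ends with a piece of the original segment, so the twisting of the ribbon is irrelevant. Suppose that we replace a piece of an edge by a truss that follows this piece, the other edges being added to the obstacle. Then the whole graph follows the same arc as before.

\smallskip
\textit{Step 1. Removing an intersection.} Let a segment~$e$ cross a line~$\ell$ at an interior point~$X$. There are two ways to push $e$ off~$\ell$. We claim that each is followed by a truss that differs from~$e$ only in an arbitrarily small neighbourhood of~$X$. This is essentially Connelly's construction~\cite{Con77}. Put
\begin{gather*}
A=(-1,-1,0),\quad C'=(-1,1,0),\quad A'=(1,-1,0),\quad C=(1,1,0),\\
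B=(0,2,h),\quad B'=(0,2,-h).
\end{gather*}
For $h\ne0$ this is a regular Bricard graph, with the half-turn about the second coordinate axis. The path $AC'A'C$ is simple, so the two cones over it with apices $B$ and~$B'$ form an embedded disc. The graph is drawn on this disc in the standard way. The projection of the disc to the horizontal plane misses the point $X=(-\frac12,-\frac12,0)$ of the segment~$AC$. Hence, for small~$h$, the disc misses a given non-horizontal line through~$X$. By a similarity, place $AC$ on~$e$ so that the horizontal plane contains the common normal of $e$ and~$\ell$. The resulting truss follows the path $AC'A'C$, which passes~$\ell$ on one side. A half-turn about~$e$ gives the other side.

\smallskip
\textit{Step 2. Needles.} In a plane containing an edge~$e$, take affine coordinates $(x,y)$ such that $e$ lies on the $x$-axis, and put
$$
A=(-1,0),\quad C'=(-1,4),\quad A'=(1,4),\quad C=(1,0),\quad B=(0,3),\quad B'=(0,1).
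$$
These points are symmetric about the normal to the plane at~$(0,2)$. The direction of the $y$-axis and the units on both axes are arbitrary, so the graph can be made long and thin. We call it, or any nearby regular Bricard graph with the same ends, a \textit{needle}. For $0<y<1$ it consists of three edges issuing from~$A$ and three edges issuing from~$C$, separated by the open triangle~$AB'C$. The part $y\ge3/4$ is the \textit{head} of the needle.

The only intersections of edges are $AB\cap B'C'$ and $CB\cap B'A'$. At both of them, push the edge containing~$B$ to the same side of the plane. By displacements normal to the plane, the result is isotopic to the graph on the two cones over the path $AC'A'C$, with $B$ raised and $B'$ lowered. So it follows this path in the complement of any line that pierces the triangle~$AB'C$. By Step~1 the two pushes can be made by trusses. After that we perturb the needle to a regular one, moving the inserted trusses by similarities.

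Thus, if a generic segment joins an edge of a truss to another edge or to an edge of~$\CO$, we can pull the first edge along this segment and across the second one. In particular, we can change any set of crossings in a generic projection of a truss and the obstacle. The thin needles used for this can be taken pairwise disjoint.

\smallskip
\textit{Step 3. The case when the segment $e=pq$ meets $\CO$ at most in its ends.} Take a generic point~$o$ at distance about~$40r$ from the centre of the ball. We work in the convex hull of~$o$ and the concentric ball of radius~$20r$, and we use the central projection from~$o$. \textit{Higher} will mean nearer to~$o$. Two lifts of the same projection with the same crossings are isotopic. Hence, by Step~2, it is enough to find a truss such that some lift of its projection follows~$\kappa$.

After a small isotopy, $\kappa$ is a polygon $p,z_1,\ldots,z_n,q$ with $z_1,z_n\in e$ and with non-parallel consecutive sides. Put a thin needle on~$e$ at~$z_1$, so that $z_2$ is its point $(0,\frac12)$. On each of the three edges issuing from its vertex~$A$, put near~$z_2$ a much thinner needle directed to~$z_3$ in the same way, and continue up to~$z_n$. In every needle, $A$ is the end that comes first on the way from~$p$. Choosing the needles generically, we obtain an embedded truss~$T$ that avoids~$\CO$.

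The standard drawing of~$T$ is a succession of pieces of three kinds: bundles of parallel edges, places where all edges of a bundle split into triples or all triples merge, and places occupied by the heads of all needles of one generation. In space these pieces run close to the following path. It goes along~$\kappa$ from $p$ to~$z_n$, and then it \textit{returns}: it visits the heads of the last generation, goes back to~$z_{n-1}$, visits the heads of the previous generation, and so on down to~$z_1$, after which it runs along~$e$ to~$q$.

Lift the projection of this path to an arc~$\kappa^*$ as follows. Up to~$z_n$ it coincides with~$\kappa$. Then it rises almost to~$o$, above $\CO$ and~$\kappa$. It runs along the return path, descending very slowly and making a level U-turn along each family of heads. It drops to~$e$ when it passes over~$z_n$ for the last time. A descending loop that lies above everything else can be shrunk. Hence $\kappa^*$ is isotopic to~$\kappa$.

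Now lift the projection of~$T$ to a thin neighbourhood of~$\kappa^*$. Place the edges of each bundle one above another, in their order in the standard drawing. Then the heads of one generation lie in disjoint layers. In each layer put $B$ above the path $AC'A'C$ and $B'$ below it, so that the head lies on a disc as in Step~2. The needles are as thin as we wish. So a small displacement within the layers puts the bundles on the vertical ribbon along~$\kappa^*$, and the discs continue this ribbon. Therefore the lift follows~$\kappa$.

\smallskip
\textit{Step 4. The general case.} Take a generic Bricard graph with ends $p$ and~$q$ in the ball of radius~$2r$. It is regular and embedded, and it avoids~$\CO$ away from its ends. Draw it on~$S$ along~$\kappa$. By an isotopy fixed on~$\CO$, push the four new vertices of the drawing to their actual positions, and put the curved edges in general position with respect to the straight ones. Apply Step~3 to the eleven edges in turn, each time adding all the other curved edges, straight edges and trusses to the obstacle. All the constructions stay within a bounded multiple of the original ball.
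\end{proof}

\section{Surfaces with seams}\label{section_seams}

Let $S\subset\E^3$ be an embedded triangulated closed connected surface. Suppose that some simple closed edge paths on~$S$ are marked as \textit{seams}, each either \textit{odd} or \textit{even}. Seams of the same parity must be disjoint, and seams of different parities may only cross at isolated points. We denote by~$N_r$ the $r$-neighbourhood of the union of the seams in~$\E^3$.

The interval $[j-1,j]$ will be called the $j$th \textit{stage}. A \textit{piecewise rigid motion} with $M$ stages is given by the following data. For $j=1,\ldots,M$, cut~$S$ along the seams that have the parity of~$j$. To every piece assign a continuous family of isometries~$T(t)$, $t\in[j-1,j]$, with $T(j-1)=\mathrm{id}$. For $x\in S$ we put $G^x_0=\mathrm{id}$ and $G^x_t=T(t)\circ G^x_{j-1}$ on the $j$th stage, where $T$ corresponds to the piece containing~$x$. For a point of a seam we choose any adjacent piece. The map $G_t(x)=G^x_t(x)$ tears the surface along the seams. We shall repair it, provided that the seams are short and the jumps are small.

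\begin{propos}\label{propos_seams}
For any $\lambda\ge1$ and~$M$ there are $D\ge100\lambda$ and $c\in(0,1)$ with the following property. Suppose that a piecewise rigid motion with $M$ stages satisfies these conditions for all~$t$.
\begin{enumerate}
\item Every seam has at most $\lambda$ edges. Among the simplices meeting~$N_D$, the edges have length at most~$\lambda$, and disjoint simplices are at distance at least~$1/\lambda$.
\item If $x$ lies on a seam, $y\in S$, and $|x-y|\le D$, then $|G^y_t(z)-G^x_t(z)|\le c$ whenever $|z-x|\le D$.
\item If $x$ lies on a seam, $y\in S$, and $|x-y|>D$, then $|G_t(x)-G_t(y)|>D/2$.
\item The map $G_t$ is injective on $S\setminus N_{D/4}$.
\end{enumerate}
Then there is an embedded flex~$P_t$, $t\in[0,M]$, of a subdivision of~$S$ such that $|P_t(y)-G_t(y)|\le D$ for all $y$ and~$t$.
\end{propos}

The essential point is that $D$ and~$c$ do not depend on the number of seams.

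\begin{proof}
\textit{Step 1. The graph of hinges.} For each seam choose six lines, its \textit{axes}, passing within distance~$1$ of it. We require that the infinitesimal rotations about them form a basis of the space of Killing fields, and that the axes of crossing seams be skew. For each seam and each stage of its parity draw on~$S$ twelve close parallel copies of the seam. We call them \textit{strands}. They come in six consecutive pairs. The two strands of a pair are given the same axis and opposite directions of rotation. On each strand mark two vertices.

Two crossing strands belong to different stages. In a small disc around their crossing, replace the later strand by the standard drawing of a Bricard graph. Do it so that the earlier strand crosses exactly the edges $AB$, $AC'$, $AB'$, and add these three \textit{crossing points} as vertices. We obtain a graph $\Gamma\subset S$, the union of the graphs~$\Gamma_j$ of all stages.

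Assign to every vertex of~$\Gamma$ a \textit{model position} in~$\E^3$. The marked vertices and the ends $A$, $C$ of the Bricard graphs go to points of the axis of their strand. The other vertices of a Bricard graph and the three crossing points are placed by Lemma~\ref{lem_crossing}, where $\ell$ and~$\ell'$ are the axes of the later and of the earlier strand. We can choose all these positions distinct, and at a distance from their seams bounded in terms of~$\lambda$. The order of the points on an axis does not matter.

\smallskip
\textit{Step 2. The model surface.} Push each vertex of~$\Gamma$ to its model position by an ambient isotopy along an arc that avoids the rest of the graph and the other model positions. Then apply Proposition~\ref{propos_truss} to each edge of~$\Gamma$ in turn, with the rest of the current graph as the obstacle. We obtain an embedded polyhedral surface~$S^*$, homeomorphic to~$S$, in which each edge of~$\Gamma$ has been replaced by a truss with straight edges. Triangulate~$S^*$ so that the trusses lie in its $1$-skeleton.

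\smallskip
\textit{Step 3. Uniformity.} In Step~2 an edge of~$\Gamma$ is disturbed only when its own ends are pushed or when its turn comes. Hence each operation of Steps 1 and~2, including the subdivision of the triangles involved, takes place in a ball of radius $r_0=r_0(\lambda)$ centred on a seam. The number of such balls meeting a unit ball is bounded in terms of $\lambda$ and~$M$. So we can perform the operations in a bounded number of rounds, with disjoint balls in each round.

Before we start, let us move the vertices of~$S$ in $N_{2r_0+2\lambda}$ to the nearest points of the lattice $q^{-1}\Z^3$, where $q>100\lambda$ is a fixed integer. By~(1), the surface remains embedded. Now, up to translations by~$\Z^3$, only finitely many labelled pictures can occur in a ball of radius~$2r_0$ centred on a seam. Here and below ``finitely many'' refers to all surfaces with the given $\lambda$ and~$M$. Let the choices in every operation depend only on the current picture in its ball, up to such translations. By induction, only finitely many pictures occur after each round.

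Consequently, there is $D_1=D_1(\lambda,M)\ge\lambda$ such that all the changes take place in~$N_{D_1}$ and move points by at most~$D_1$. Put $D=100D_1$. Only finitely many systems of axes, Bricard graphs and trusses occur, up to translation. Also, disjoint simplices of~$S^*$ meeting $N_{0.95D}$ are at distance at least $d=d(\lambda,M)>0$.

\smallskip
\textit{Step 4. The motion.} Below, \textit{small} means tending to zero with~$c$. By Step~3 this will be uniform over the surface. By induction on~$j$, we define the motions of the components of $S\setminus\Gamma_j$ during the $j$th stage, and the positions of the vertices of~$\Gamma_j$ at time~$j-1$. The positions of the crossing points with later strands are fixed only at the later stage. At every step, the motions accumulated near a point~$x$ of a seam will differ from~$G^x_t$ by a small amount.

The components outside the bands of strands move as prescribed. Take a seam with the parity of~$j$ and a point~$x$ on it. Place its axes, the marked vertices, and the ends of the Bricard graphs by applying $G^x_{j-1}$ to their model positions. Let $T_-(t)$ and~$T_+(t)$ be the prescribed motions of the two sides of the seam. By~(2), we have
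$$
T_-(t)^{-1}T_+(t)=R_1(\beta_1(t))\cdots R_6(\beta_6(t)),
$$
where $R_i(\beta)$ is the rotation about the $i$th axis through the angle~$\beta$, and the functions~$\beta_i$ are continuous, small, and vanish at $t=j-1$. Give the two strands of the $i$th pair the angles $\max(\beta_i,0)$ and $\min(\beta_i,0)$. Move the bands between consecutive strands by $T_-(t)$ composed with the corresponding partial products.

Consider a crossing with an earlier strand. The disc around it meets no other strands. So the previous stages have carried the axis of the earlier strand, at this place, to a well-defined line. This line is close to the $G^x_{j-1}$-image of its model position. Apply Lemma~\ref{lem_crossing} to it. We obtain the remaining vertices of the Bricard graph and the three crossing points, all close to the images of their model positions. We also obtain the motions of the six inner regions. Traced back in time, the crossing points lie on the axis of the earlier strand during its own stage.

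After all stages are done, the following holds. During the $j$th stage, the regions on the two sides of an edge of~$\Gamma_j$ differ by a small rotation about the line through the ends of this edge. Place the truss of this edge at time~$j-1$ by a similarity close to~$G^x_{j-1}$ that takes its ends to their actual positions. Move its inner regions according to~(H). A truss crosses nothing, so at all other stages it moves as a whole.

Thus every region cut out of~$S^*$ by the trusses has a rigid motion on~$[0,M]$, and all regions adjacent to a vertex give it the same trajectory. Place the vertices of the triangulation that subdivide edges of trusses on the corresponding actual edges, in the same ratios. Let every other vertex start at its position in~$S^*$ and move with its region. Each triangle lies in the closure of one region, so we obtain a flex~$P_t$.

\smallskip
\textit{Step 5. Embeddedness.} By construction and~(2), if $x$ lies on a seam, then $P_t$ differs from~$G^x_t$ by a small amount on the part of~$S^*$ within distance~$0.95D$ of~$x$. Choose $c$ so that this amount is less than $\min(d/2,1)$. Outside~$N_{2D_1}$ we have $P_t=G_t$. In particular, $|P_t-G_t|\le D_1+2$ everywhere, if $S^*$ is identified with~$S$.

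Let $y\ne y'$ be points of~$S^*$. If both lie outside~$N_{D/4}$, their images are distinct by~(4). Otherwise we may assume that $|y-x|\le D/4$ for a point~$x$ of a seam. If $|y'-x|\le0.9D$, the images are distinct because disjoint simplices in this ball remain disjoint. If $|y'-x|>0.9D$, then (2) and~(3) give $|P_t(y')-G_t(x)|>D/2-D_1-2$, whereas $|P_t(y)-G_t(x)|\le D/4+1$. Hence $P_t$ is injective.
\end{proof}

\section{Corrugated collars}\label{section_collar}

From now on we assume that the volume of~$\Omega_t$ is constant, and we fix $\eps>0$. For an embedding $\Psi\colon\Sigma\times[0,1]\to\E^3$, the surfaces $\Psi(\cdot,s)$ will be called its \textit{leaves}. We denote by~$\nu$ the unit normal to the leaves pointing towards increasing~$s$, and we call $h=\langle\partial_s\Psi,\nu\rangle$ the \textit{thickness}.

\begin{propos}\label{propos_collar}
There are a Riemannian metric~$g$ on~$\Sigma$, an integer~$M$, and numbers $\mu,L>0$ with the following property. For every $\eta>0$ there is a continuous family of embeddings $\Psi_t\colon\Sigma\times[0,1]\to\E^3$, $t\in[0,M]$, smooth on each stage, such that:
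\begin{enumerate}
\item $|\Psi_t(x,s)-f_{t/M}(x)|<\eps/2$ and $|\partial_s\Psi_t|\le L$.
\item The metric induced on every leaf differs from~$g$ by at most~$\eta$.
\item The leaf $s=1$ does not move during odd stages, and the leaf $s=0$ does not move during even stages.
\item The thickness is a sum $h_t=h^1_t+h^2_t$ of two continuous functions $h^1_t,h^2_t\ge\mu$ such that $h^1_t$ is constant in~$t$ on odd stages and $h^2_t$ is constant in~$t$ on even stages.
\end{enumerate}
\end{propos}

The functions $h^1$ and~$h^2$ will be the thicknesses of the air and of the solid. We use the corrugations of Nash and Kuiper, with loops chosen so that the leaves stay transversal to~$\partial_s\Psi$. Integrals over~$\theta$ are taken with respect to the probability measure on a circle or a torus.

\begin{lem}\label{lem_loop}
Let $\sigma\colon\R\to(0,\pi)$ be an increasing diffeomorphism. Then the formula
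$$
Z(m,b^2)=\int e^{i\sigma(m+b\cos\theta)}\,d\theta
$$
defines a diffeomorphism of\/ $\R\times[0,\infty)$ onto the half-disc $\{z\in\C: |z|\le1,\ \Im z>0\}$.
\end{lem}

\begin{proof}
The integral is even in~$b$, so $Z$ is smooth. We have $|Z|=1$ if and only if $b=0$. For $b=0$, the partial derivatives of~$Z$ are $i\sigma'e^{i\sigma}$ and $\frac14(i\sigma''-\sigma'^2)e^{i\sigma}$, which are linearly independent over~$\R$. For $b>0$, write $\sigma_k$ and~$\sigma'_k$ for the values at $m+b\cos\theta_k$. Then
$$
\Im\bigl(\overline{\partial_mZ}\,\partial_bZ\bigr)=\frac12\iint\sin(\sigma_2-\sigma_1)(\cos\theta_2-\cos\theta_1)\,\sigma_1'\sigma_2'\,d\theta_1d\theta_2>0.
$$
So $Z$ is a local diffeomorphism. It is proper, since $\Im Z\to0$ as $|m|+b\to\infty$. Hence it is a covering of a simply connected space.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propos_collar}]
\textit{Step 1. A collar with two times.} In coordinates $(x,s)$ on a tubular neighbourhood of~$f_t(\Sigma)$, the contraction of the velocity~$\dot f_t$ with the volume form is $\beta_t+ds\wedge\gamma_t$, where $\beta_t$ and~$\gamma_t$ are forms on~$\Sigma$. Since the volume is constant and $\Sigma$ is connected, $\beta_t=d\beta'_t$, with $\beta'_t$ smooth in~$t$. This is the only place where we use the hypothesis on the volume. Cutting off the form $\beta'_t+s\gamma_t$, we obtain a compactly supported $1$-form~$\alpha_t$ on~$\E^3$. The vector field corresponding to~$d\alpha_t$ generates a volume-preserving flow~$\varphi_t$ with $\varphi_t\circ f_0=f_t$.

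Let $\Phi_0\colon\Sigma\times[-1,2]\to\E^3$ be a collar of~$f_0$, with $s$ increasing outwards. Take it so thin that $\Phi_t=\varphi_t\circ\Phi_0$ stays within~$\eps/4$ of~$f_t$. Let $\rho(s)\in[0,1]$ be a smooth function equal to~$1$ for $s\le1/4$ and to~$0$ for $s\ge3/4$. By means of~$\Phi_t$, regard it as a function on~$\E^3$, equal to~$1$ inside the collar's inner boundary and to~$0$ outside its outer boundary. Let $\Phi_{t_1t_2}$ be the composition of~$\Phi_{t_2}$ with the flow, from time~$t_2$ to time~$t_1$, of the field corresponding to $d(\rho\alpha_t)$. We consider only pairs $(t_1,t_2)$ in a thin closed strip along the diagonal. Then $\Phi_{t_1t_2}=\Phi_{t_1}$ near $s=0$, and $\Phi_{t_1t_2}=\Phi_{t_2}$ near $s=1$. All the maps $\Phi=\Phi_{t_1t_2}$ induce the same volume form.

\smallskip
\textit{Step 2. Formal corrugation.} Let $F_0$ be the differential of~$\Phi$ along the leaves. For a linear map $F\colon T_x\Sigma\to\R^3$, we denote by~$|F|^2$ the induced quadratic form. Choose finitely many charts with coordinates $(x_1,x_2)$, and a partition of unity $\sum\chi_\alpha^2=1$ with smooth $\chi_\alpha\ge0$. Put
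$$
g=\Lambda\sum_\alpha\chi_\alpha^2\bigl(dx_1^2+dx_2^2+d(x_1+x_2)^2\bigr).
$$
In each chart the three squares form a basis of the quadratic forms. So, for large~$\Lambda$,
$$
g-|F_0|^2=\sum_{i=1}^pa_i^2\,d\phi_i^2 .
$$
Here the $\phi_i$ are smooth functions on~$\Sigma$, each $a_i\ge0$ is a smooth function of $x$ and~$F_0$, and $d\phi_i\ne0$ on the support of~$a_i$.

We define linear maps $F_i=F_{i-1}+u_i\otimes d\phi_i$, depending on additional angles $\theta_1,\ldots,\theta_i$, with images transversal to~$\partial_s\Phi$. Let $\zeta$ span the kernel of~$d\phi_i$. Let $\xi$ be the vector with $d\phi_i(\xi)=1$ and $F_{i-1}\xi\perp F_{i-1}\zeta$. Identify the plane $(F_{i-1}\zeta)^\perp$ isometrically with~$\C$, so that the projection of~$\partial_s\Phi$ is real and positive and $\Im F_{i-1}\xi>0$. Put $r^2=|F_{i-1}\xi|^2+a_i^2$, find $m$ and $b\ge0$ from the equation $Z(m,b^2)=F_{i-1}\xi/r$, and set
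$$
u_i=re^{i\sigma(m+b\cos\theta_i)}-F_{i-1}\xi
$$
(in the exponent, $i$ is the imaginary unit). By Lemma~\ref{lem_loop}, $b$ is the product of~$a_i$ and a smooth function. Hence $u_i$ is smooth and vanishes where $a_i=0$. The mean of~$u_i$ over~$\theta_i$ is zero, $|F_i|^2=|F_{i-1}|^2+a_i^2d\phi_i^2$, and transversality is preserved.

Thus $F=F_p$ is isometric for~$g$. Let $e_1,e_2$ be a $g$-orthonormal frame, oriented so that
$$
\hat h(x,s,t_1,t_2,\theta)=\det(Fe_1,Fe_2,\partial_s\Phi)
$$
is positive. By compactness, $\hat h\ge12\mu$ for some $\mu>0$. The determinant is an affine function of~$u_i$ at each step. Therefore the mean of~$\hat h$ over $\theta=(\theta_1,\ldots,\theta_p)$ equals $\det(F_0e_1,F_0e_2,\partial_s\Phi)$. By Step~1, \textit{this mean does not depend on $t_1$ and~$t_2$.}

\smallskip
\textit{Step 3. Averaging.} Let $M$ be even. Let $(t_1,t_2)$ move from $(0,0)$ to~$(1,1)$ along a staircase, so that $t_1$ increases by~$2/M$ on each odd stage and $t_2$ increases by~$2/M$ on each even stage. Let the angles move by the law
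\begin{equation}\label{eq_theta}
\theta=\theta^0+\bigl(\rho t_1+(1-\rho)t_2\bigr)\,\omega,
\end{equation}
where $\omega\in\R^p$ has rationally independent coordinates. Define~$\hat h^2$ as follows. Initially it equals $\rho\hat h+3\mu(1-2\rho)$. It has the same increments as~$\hat h$ on odd stages, and it is constant on even stages.

Let $M\to\infty$, and denote by~$\tau$ the common limit of $t_1$ and~$t_2$. The increments of~$\hat h^2$ form a Riemann sum for the integral of $\partial_{t_1}\hat h+\rho\,\omega\cdot\partial_\theta\hat h$ along the diagonal. The total derivative of~$\hat h$ along the diagonal is $\partial_{t_1}\hat h+\partial_{t_2}\hat h+\omega\cdot\partial_\theta\hat h$. Hence, uniformly,
$$
\hat h^2-\rho\hat h\ \longrightarrow\ 3\mu(1-2\rho)+\int_0^\tau\bigl((1-\rho)\,\partial_{t_1}\hat h-\rho\,\partial_{t_2}\hat h\bigr)(x,s,\tau',\tau',\theta^0+\tau'\omega)\,d\tau'.
$$
By Step~2, the function under the integral has zero mean over the torus. Approximating it by trigonometric polynomials in~$\theta$, we see that the integral tends to zero, uniformly in $x,s,\theta^0,\tau$, as $\omega$ tends to infinity along a fixed ray. Since $\hat h\ge12\mu$, both $\rho\hat h+3\mu(1-2\rho)$ and its complement to~$\hat h$ are at least~$3\mu$. So we can fix first~$\omega$ and then~$M$ so that
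\begin{equation}\label{eq_margin}
\hat h^2\ge2\mu,\qquad \hat h-\hat h^2\ge2\mu
\end{equation}
for all $x,s,\theta^0$ and~$t$. We also take $M$ so large that $\Phi$ stays within~$\eps/3$ of~$f_{t/M}$.

\smallskip
\textit{Step 4. Actual corrugation.} Let $U_i$ be the primitive of~$u_i$ with respect to~$\theta_i$ with zero mean. Put
$$
\Psi_t=\Phi+\sum_{i=1}^p\frac{U_i}{n_i},
$$
where $\theta$ is given by~\eqref{eq_theta} with $\theta^0_i=n_i\phi_i(x)$. Let $n_1$ and all the ratios $n_{i+1}/n_i$ tend to infinity. Then $\Psi_t-\Phi$ and $\partial_s\Psi_t-\partial_s\Phi$ tend to zero uniformly, and so does the difference between the leafwise differential of~$\Psi_t$ and~$F$. This gives (1) and~(2), with $L=1+\max|\partial_s\Phi|$. Near $s=0$ all the data depend only on~$t_1$, and near $s=1$ only on~$t_2$, which gives~(3). The thickness of~$\Psi_t$ is uniformly close to~$\hat h$. Define~$h^2$ from it in the same way as $\hat h^2$ was defined from~$\hat h$, and put $h^1=h-h^2$. Since $M$ is fixed, (4) follows from~\eqref{eq_margin}.

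Finally, $\Psi_t$ is a local diffeomorphism of $\Sigma\times[-1,2]$ that has the same orientation as the embedding~$\Phi$ and is uniformly close to it. Its degree at each point of $\Psi_t(\Sigma\times[0,1])$ is that of~$\Phi$, so such a point has exactly one preimage.
\end{proof}

\section{Construction of the polyhedron}\label{section_constr}

We take $g$, $M$, $\mu$, $L$ from Proposition~\ref{propos_collar}, and we fix a smooth triangulation of~$\Sigma$. The other constants are chosen in the order
$$
\lambda;\quad D,\,c;\quad m;\quad R;\quad H;\quad w;\quad \eta;\quad N.
$$
The number~$\lambda$ will depend only on~$g$ and the triangulation. The numbers $D$ and~$c$ are given by Proposition~\ref{propos_seams}. We put $m=\lceil10D\rceil$, $L'=(2M+2)L$, and $R=100mL'/c$. We write~$o(1)$ for a quantity that can be made arbitrarily small by taking $w$ large, then $\eta$ small, and then $N$ large. Put $\delta=1/N$.

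\subsection{The sheets}
Let $\Psi_t$ be the family corresponding to~$\eta$. The polar decomposition of the leafwise differential gives rotations $Q_t(x,s)$ such that $Q_0=\mathrm{id}$, $Q_t\nu_0=\nu_t$, and $d_x\Psi_t=Q_t\,d_x\Psi_0+O(\eta)$. Write
$$
Q_t^{-1}\partial_s\Psi_t=v^1_t+v^2_t,
$$
where $v^1_0=h^1_0\nu_0$, the vector~$v^1_t$ is constant on odd stages, and $v^2_t$ is constant on even stages. These conditions determine the two vectors, and
$$
\langle v^i_t,\nu_0\rangle=h^i_t\ge\mu,\qquad |v^i_t|\le L'.
$$
For any integer~$k$, the symbols $v^k$ and~$h^k$ will mean $v^1$, $h^1$ if $k$ is odd and $v^2$, $h^2$ if $k$ is even.

Adjacent sheets of the laminate will slide over each other by distances comparable with their spacing, whereas Proposition~\ref{propos_seams} allows only small jumps. So we widen the spacing near the seams, and we put the seams of different layers in different places to make room for this. For a sufficiently large~$H$, choose a smooth $H$-periodic function~$\beta$ such that
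$$
\beta'=-1\ \text{ on }[-m-3,m+3],\qquad -1\le\beta'\le\frac{\mu}{6R}\ \text{ everywhere.}
$$
Let $\xi_1,\xi_2,\xi_3$ be the coordinates of~$f_0$. Put
$$
b_k(x)=R\sum_{i=1}^3\beta\Bigl(\frac{\xi_i(x)}{w\delta}-k\Bigr),
$$
and let $Z_k\subset\Sigma$ be the set on which at least one of the three numbers $\xi_i/(w\delta)-k$ is within distance~$1$ of~$H\Z$. Then
\begin{equation}\label{eq_b}
\begin{aligned}
-\mu/2\le b_l-b_{l-1}&\le3R&&\text{everywhere,}\\
b_l-b_{l-1}&\ge R-\mu/3&&\text{within distance $o(w\delta)$ of $Z_k$, if $|l-k|\le m$.}
\end{aligned}
\end{equation}
For $k=0,\ldots,2N$ put
$$
y_k(x,t)=\Psi_t\Bigl(x,\frac{k\delta}2\Bigr)+\delta\,Q_t\Bigl(b_k(x)\nu_0+\frac{\eps_k}2\bigl(v^1_t-v^2_t\bigr)\Bigr),
$$
where $\eps_k=1$ for odd~$k$ and $\eps_k=0$ for even~$k$. All functions of $(x,s)$ are evaluated at $s=k\delta/2$. We have
\begin{equation}\label{eq_step}
y_k-y_{k-1}=\delta\,Q_t\bigl(v^k_t+(b_k-b_{k-1})\nu_0\bigr)+o(\delta).
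\end{equation}

\begin{constr}\label{constr}
(1) Cut each triangle of the fixed triangulation of~$\Sigma$ into $n^2$ equal triangles, where $n=\lceil1/(R\delta)\rceil$. Denote the result by~$\CT$, and the dual cell decomposition by~$\CT^*$.

(2) The $k$th \textit{sheet} is the third barycentric subdivision of~$\CT$, with its vertices~$x$ placed at the points $y_k(x,0)$. The $k$th \textit{layer} lies between the sheets $k-1$ and~$k$.

(3) Let $E_k$, $k=1,\ldots,2N$, be the graph formed by the edges meeting~$Z_k$. Here we take the edges of~$\CT$ if $k$ is odd, and the edges of~$\CT^*$ if $k$ is even. For each vertex of~$E_k$, remove its open star from the sheets $k-1$ and~$k$, and join the two boundary polygons by a prismatic \textit{tube}. Subdivide the tube by its middle polygon, the \textit{waist}, and triangulate it. We obtain a closed connected surface~$S$, like a stack of perforated sheets of stamps.

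(4) For each edge of~$E_k$, its two copies on the sheets $k-1$ and~$k$, together with two generators of the tubes at its ends, form a loop. We declare this loop a seam with the parity of~$k$. We declare the waists of the tubes of the $k$th layer to be seams of the opposite parity. Seams of the same parity are disjoint, and seams of different parities cross at isolated points.

(5) Cut $S$ along the seams with the parity of a stage~$j$. One piece is an extreme sheet with its half-tubes, namely the sheet~$2N$ for odd~$j$ and the sheet~$0$ for even~$j$. We keep it fixed during this stage. Every other piece lies in a \textit{tile}. A tile is the part of the two sheets of a layer $k\equiv j\pmod2$ over a component of $\Sigma\setminus E_k$, together with the adjacent parts of tubes. Choose a point~$x_0$ in this component, and move the tile by the isometries
$$
z\longmapsto y_k(x_0,t)+Q_tQ_{j-1}^{-1}\bigl(z-y_k(x_0,j-1)\bigr),
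$$
where $Q$ is evaluated at $(x_0,k\delta/2)$.
\end{constr}

\subsection{The local picture}
Let $\pi\colon S\to\Sigma$ be the natural projection. We assign each point of a tube to the sheet to which its half of the tube is attached.

\begin{lem}\label{lem_track}
Let a point $z\in S$ be assigned to the $k$th sheet, and let $x=\pi(z)$. Then the isometry~$G^z_t$ has linear part $Q_t(x,k\delta/2)+o(1)$ and takes $y_k(x,0)$ to $y_k(x,t)+o(\delta)$.
\end{lem}

\begin{proof}
A component of $\Sigma\setminus E_k$ that meets a level $\xi_i\in w\delta(k+H\Z)$ is a single cell. Hence all components have diameter $O(Hw\delta)$. On such a set the functions $Q_t$, $\nu_0$, $v^i_t$ vary by~$o(1)$, and
$$
\Psi_t(x,s)-\Psi_t(x_0,s)=Q_t\bigl(\Psi_0(x,s)-\Psi_0(x_0,s)\bigr)+O(\eta Hw\delta)+o(\delta).
$$
So the motion of a tile of the $k$th layer takes $y_k(x,j-1)$ to $y_k(x,t)+o(\delta)$. The same is true for the sheet $k-1$ by~\eqref{eq_step}, because $v^k_t$ is constant on the stages with the parity of~$k$. For the extreme sheets it is true by condition~(3) of Proposition~\ref{propos_collar}. The errors are summed over at most $M$ stages.
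\end{proof}

Fix a number~$C$ independent of $w$, $\eta$ and~$N$. A \textit{window} is the part of~$S$ formed by at most $C$ consecutive sheets and their tubes over a disc of radius~$C\delta$ in~$\Sigma$. In a window every~$b_k$ varies by~$o(1)$, since $w$ is large. Take $\delta$ as the unit of length, and use the frame that moves with one point of the window. By Lemma~\ref{lem_track} and~\eqref{eq_step}, up to errors~$o(1)$, we have the following picture.

\smallskip
(W) \textit{The sheets are parallel planes. Each sheet moves by translations, together with its half-tubes. The displacement of the sheet~$k$ relative to the sheet $k-1$ is $v^k_t-v^k_0$. The height of the sheet~$k$ above the sheet $k-1$ is $h^k_t+b_k-b_{k-1}$.}
\smallskip

By~\eqref{eq_b}, this height is always at least~$\mu/2$. Near a seam it lies between $R$ and~$4R$ for all layers within $m$ of the layer of the seam.

We can choose~$C$ so that any two points whose images under~$G_t$ are at distance at most~$2DR\delta$ lie in a common window. Indeed, $G_t$ differs from~$\Psi_t$ by at most~$C'\delta$, where $C'$ does not depend on $w$, $\eta$ and~$N$. Since $\Psi_t$ is an embedding, the corresponding points of $\Sigma\times[0,1]$ approach each other as $N\to\infty$. And the inverse of the differential of~$\Psi_t$ is bounded in terms of $\mu$ and~$L$.

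\subsection{Proof of Theorem~\ref{theorem_main}}
Applying~(W) at $t=0$, we see that $S$ is embedded. We now take $R\delta$ as the unit of length, and we check the conditions of Proposition~\ref{propos_seams}.

\textit{Condition~(1).} Within distance~$2D$ of a seam, the sheets are almost parallel planes at consecutive distances between $1-o(1)$ and~$4+o(1)$. The tubes are almost orthogonal to them, since $L'/R$ is small. The sizes and shapes of the triangles are controlled by~$g$ and the fixed triangulation. So the condition holds with a number~$\lambda$ that does not depend on the later constants. We take $\lambda\ge10$, so that all tubes lie in~$N_{D/4}$.

\textit{Condition~(2).} The points within distance~$D$ of a seam are assigned to sheets whose numbers differ from the number of its layer by less than~$m$. By~(W), their displacement relative to the seam is at most $2mL'/R+o(1)<c$, and their relative rotation is~$o(1)$.

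\textit{Condition~(3).} Let $x$ lie on a seam of the $k$th layer, and let $|x-y|>D$. We may assume that $x$ and~$y$ lie in a common window. Let $y$ be assigned to the sheet~$l$. If $|l-k|\le m$, then the distance between the two points changes by less than~$1$. If $|l-k|>m$, then the heights of their sheets differ by at least $m-2$ at all times. A half-tube has length less than~$3$, and $m\ge10D$. In both cases $|G_t(x)-G_t(y)|>D/2$.

\textit{Condition~(4).} Suppose that two points outside~$N_{D/4}$ have the same image under~$G_t$. They lie on sheets, in a common window. The heights in~(W) are bounded below, so they lie on the same sheet, and their initial distance is~$o(1)$. Then no seam separates them. So they are moved by the same isometry, and they coincide.

Proposition~\ref{propos_seams} now gives an embedded flex~$P_t$ of a subdivision of~$S$ that differs from~$G_t$ by at most~$DR\delta$ in the original units. For large~$N$, Lemma~\ref{lem_track} and condition~(1) of Proposition~\ref{propos_collar} give
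$$
|P_t(y)-f_{t/M}(\pi(y))|<\eps .
$$
Over a point of~$\Sigma$ away from the tubes there are $2N+1$ sheets, with alternating orientations. So $\pi$ has degree one for a suitable orientation of~$S$. It remains to rescale the time.\qed

\section{Conclusion}\label{section_concl}

The total mean curvature and the Dehn invariant are not continuous functions of a body, which explains why they give no obstruction in Theorem~\ref{theorem_main}. The theorem also contains a strong form of Alexandrov's result~\cite{Ale20} in dimension three. The first Dirichlet eigenvalue is monotone under inclusion of domains. So, deforming a round ball into a thin rod, we see that this eigenvalue can increase by an arbitrarily large factor during an embedded flex.

Our proof does not control the topological type of the polyhedron. The handles keep the seams short, and the genus tends to infinity as $\eps\to0$. Also, the flex is a concatenation of finitely many stages, and different hinges work at different stages. Thus it typically passes through many irreducible components of the configuration space, in contrast with the flexes of the cross-polytopes in~\cite{Gai13}. Finally, the arguments of Section~\ref{section_truss} are three-dimensional. This leaves the following questions.

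\begin{problem}
Can the polyhedron in Theorem~\ref{theorem_main} be chosen homeomorphic to~$\Sigma$? Can the flex be chosen real analytic in~$t$?
\end{problem}

\begin{problem}
Does Theorem~\ref{theorem_main} hold for hypersurfaces in~$\E^n$, $n\ge4$?
\end{problem}

\end{document}
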